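# The sharp Cwikel–Lieb–Rozenblum inequality in dimensions three and four

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $-\Delta-V$ has at most $\frac{4}{3\sqrt3\,\pi^2}\int V_+^{3/2}$ negative eigenvalues in $\mathbb R^3$, and at most $\frac{3}{32\pi^2}\int V_+^2$ in $\mathbb R^4$. Both constants are optimal. This proves the Lieb–Thirring conjecture for the number of bound states in these dimensions. The same constants work for matrix potentials and arbitrary gauge fields. We also obtain sharp bounds with subcritical and critical Hardy terms, and improve the best known constant in every higher dimension.

## 1. Introduction and results

For a Schrödinger operator $H$, let $\mathcal N(H)$ be the supremum of the dimensions of spaces of smooth, compactly supported functions on which its quadratic form is negative definite. By Glazman's lemma, this counts the negative eigenvalues. The Cwikel–Lieb–Rozenblum (CLR) inequality [Cw, Li, Ro] states that for $d\ge3$,
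$$
\mathcal N(-\Delta-V)\le L_{0,d}\int_{\mathbb R^d}V_+^{d/2}\,dx .
$$
It is the endpoint case of the Lieb–Thirring inequalities
$$
\operatorname{tr}(-\Delta-V)_-^\gamma\le L_{\gamma,d}\int_{\mathbb R^d} V_+^{\gamma+d/2}\,dx,
$$
and it implies all of them in these dimensions. Throughout, $L_{\gamma,d}$ denotes the optimal constant. Endpoint inequalities are also known for other operators, such as the fourth-order Hardy–Rellich operators of Ekholm and Enblom [EE]. But even for the Laplacian, the optimal endpoint constant was known only for $d=1$, $\gamma=1/2$ [HLT].

### Previous results

Put
$$
\lambda_d=\frac{d(d-2)}4,\qquad S_d=\lambda_d|\mathbb S^d|^{2/d},\qquad L^{\rm cl}_{\gamma,d}=\frac{\Gamma(\gamma+1)}{(4\pi)^{d/2}\,\Gamma(\gamma+1+d/2)} .
$$
Here $S_d$ is the sharp Sobolev constant, so potentials with one bound state give $L_{0,d}\ge S_d^{-d/2}$. The conjecture that equality holds in low dimensions goes back to 1976 [GMGT, LT]; see the survey [Fr]. Glaser, Grosse and Martin [GGM] proved it for radial potentials in $d=4$ and showed that equality fails for $d\ge7$.

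For $d=3,4$ the best upper bounds have remained those of Lieb [Li]. For $d\ge5$ they are due to Carvalho Corso and Ried [CR], who optimized the method of [HKRV]. The table lists bounds on $L_{0,d}/L^{\rm cl}_{0,d}$.

| $d$ | previous upper bound | this paper |
|---|---|---|
| $3$ | $6.869\ldots$ [Li] | $=8/\sqrt3=4.618\ldots$ |
| $4$ | $6.033\ldots$ [Li] | $=3$ |
| $\ge5$ | from $5.888\ldots$ down to $5.342\ldots$ as $d\to\infty$ [CR] | $\le3$ |

Laptev and Weidl [LW] proved that $L_{\gamma,d}=L^{\rm cl}_{\gamma,d}$ for $\gamma\ge3/2$ and all $d$. The one-dimensional conjecture was recently proved by Read and Schulz [RS] for $\gamma=1$, and in [OA] for $1/2<\gamma<3/2$. By separation of variables, [RS] also gives the radial case of the CLR conjecture in $d=3$. However, no constant $L_{\gamma,d}$ with $d\ge2$ and $\gamma<3/2$ had been determined; see the introduction of [Ba].

### New results

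Let $\mathbb H_n$ denote the Hermitian $n\times n$ matrices.

**Theorem 1.** *Let $d\in\{3,4\}$ and $n\ge1$. Let $A_1,\dots,A_d\in L^2_{\rm loc}(\mathbb R^d;\mathbb H_n)$ and $V\in L^1_{\rm loc}(\mathbb R^d;\mathbb H_n)$. Then*
$$
\mathcal N\big((-i\nabla+A)^2-V\big)\le S_d^{-d/2}\int_{\mathbb R^d}\operatorname{tr}V_+^{d/2}\,dx .
$$
*In particular,*
$$
L_{0,3}=\frac{4}{3\sqrt3\,\pi^2},\qquad L_{0,4}=\frac{3}{32\pi^2}.
$$

The bound is optimal for every prescribed number $k$ of bound states, as one sees from $k$ near-optimizers of the Sobolev inequality with disjoint supports. We deduce it from a geometric statement.

**Theorem 2.** *Let $M$ be a closed connected Riemannian manifold of dimension $d\in\{3,4\}$ with $\operatorname{Ric}\ge d-1$. Let $\mathcal E\to M$ be a Hermitian vector bundle with a smooth unitary connection, and let $V$ be a bounded measurable Hermitian endomorphism of $\mathcal E$. Then*
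$$
\mathcal N(\nabla^*\nabla+\lambda_d-V)\le\frac{1}{\lambda_d^{d/2}\operatorname{vol}M}\int_M\operatorname{tr}V_+^{d/2}\,d{\rm vol}.
$$

**Corollary 3.** *For every $d\ge4$ one has $L_{0,d}\le3L^{\rm cl}_{0,d}$.*

**Corollary 4.** *Let $d\in\{3,4\}$ and $h_d=(d-2)^2/4$, and use test functions supported away from the origin. For $0<\alpha\le1$,*
$$
\mathcal N\Big(-\Delta-\frac{(1-\alpha^2)h_d}{|x|^2}-V\Big)\le\alpha^{1-d}S_d^{-d/2}\int_{\mathbb R^d}V_+^{d/2}\,dx .
$$
*On the unit ball with Dirichlet boundary conditions,*
$$
\mathcal N\Big(-\Delta-\frac{h_d}{|x|^2}-V\Big)\le S_d^{-d/2}\int_{|x|<1}V_+^{d/2}\Big(1+(d-2)\log\frac1{|x|}\Big)^{d-1}dx .
$$
*Both constants are optimal.*

Logarithmic bounds of the second kind, without optimal constants, appear in [DFLNN]. The corresponding sharp Sobolev inequality is in [AFT].

Theorem 2 also determines all the higher Yamabe invariants [AH] of $\mathbb S^3$ and $\mathbb S^4$. For a conformally round metric, let $\mu_k$ be the $k$-th eigenvalue of the conformal Laplacian, normalized to have principal part $-\Delta$. Taking $V$ proportional to the conformal factor of the metric gives the sharp bound $\mu_k\operatorname{vol}^{2/d}\ge k^{2/d}S_d$.

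Some restriction on $d$ is necessary in Theorem 2. The spinor bundle of $\mathbb S^6$ has rank $8$, and its Killing spinors span a $16$-dimensional space on which $\nabla^*\nabla=3/2$. The analogue of Theorem 2 would give $16\le8(5/4)^3=15.625$. We do not settle the scalar conjecture for $d=5,6$.

### Method

To $N$ bound states we associate their pointwise Gram matrix $\rho(x)$. Its Fisher information, in the sense of Helstrom [He], bounds their kinetic energy from below. The main observation is that the Bochner identity behind the sharp Sobolev inequality [Ob, GS, BV] extends to matrix fields, and that its commutator terms have a favourable sign.

For $d=3$ this gives a rigidity theorem, which we apply to a min–max problem over the congruences $\rho\mapsto C\rho C^*$. For $d=4$ we solve a matrix Riccati equation and use a matrix form of the Gauss–Bonnet bound for the Yamabe constant (compare [Gu]).

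Completing the square with a Hermitian matrix field is also a key step in [RS]. Optimizing over recombinations $C$ of the states, and selecting a triangular $C$ topologically, are modelled on the one-dimensional argument of [OA]. No result of those papers is used. The proofs of Theorems 1 and 2 need only standard elliptic theory, matrix analysis and Sard's theorem.

## 2. A Bochner formula for matrix-valued one-forms

In Sections 2–5, $M$ is as in Theorem 2 and $\int$ denotes integration against the **normalized** volume. We write $\bar\rho=\int\rho$. For matrix-valued tensors,
$$
|X|^2=\operatorname{tr}X^*X,\qquad \langle X,Y\rangle=\operatorname{Re}\int\operatorname{tr}X^*Y,\qquad \|X\|^2=\langle X,X\rangle,
$$
with summation over all tensor indices in an orthonormal frame. Scalars are identified with multiples of the identity matrix, and $\{X,Y\}=XY+YX$.

For a smooth $\mathbb H_N$-valued one-form $B$ we always write
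$$
a=\sum_i\nabla_iB_i,\qquad b=\sum_iB_i^2,\qquad \omega_{ij}=\nabla_iB_j-\nabla_jB_i,\qquad c_{ij}=[B_i,B_j].
$$
Thus $\int a=0$, $b\ge0$ and $\operatorname{tr}b=|B|^2$.

**Lemma 5.** *For $\theta\in\mathbb R$, the vector field*
$$
X_i=\operatorname{tr}\Big(\sum_jB_j\nabla_jB_i-(a+\theta b)B_i\Big)
$$
*satisfies*
$$
\operatorname{div}X\ge\frac{\theta^2|c|^2-|\omega|^2}{4}+(d-1)|B|^2-\frac{d-1}{d}\Big(|a|^2+\theta\,\frac{d+2}{d-1}\operatorname{tr}ab+\theta^2|b|^2\Big).\tag{2.1}
$$
*Moreover,*
$$
|c|^2\le4|b|^2,\qquad \|\nabla B\|^2\le\|a\|^2+\tfrac12\|\omega\|^2.\tag{2.2}
$$

*Proof.* Put $H_{ij}=\frac12(\nabla_iB_j+\nabla_jB_i)$ and $T_{ij}=\frac12\{B_i,B_j\}$. The Ricci identity and cyclicity of the trace give
$$
\sum_i\nabla_i\operatorname{tr}\Big(\sum_jB_j\nabla_jB_i-aB_i\Big)=|H|^2-\tfrac14|\omega|^2-|a|^2+\sum_{i,j}\operatorname{Ric}_{ij}\operatorname{tr}B_iB_j,\tag{2.3}
$$
$$
\sum_i\nabla_i\operatorname{tr}(bB_i)=\operatorname{tr}ab+2\sum_{i,j}\operatorname{tr}H_{ij}T_{ij}.\tag{2.4}
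$$
The Ricci term is at least $(d-1)|B|^2$.

The Hermitian and skew-Hermitian parts of $B_iB_j$ are $T_{ij}$ and $\frac12c_{ij}$. Hence
$$
|T|^2+\tfrac14|c|^2=\sum_{i,j}\operatorname{tr}B_jB_i^2B_j=|b|^2.\tag{2.5}
$$
Since $\sum_i(H-\theta T)_{ii}=a-\theta b$, we have $|H-\theta T|^2\ge\frac1d|a-\theta b|^2$. By (2.5), this reads
$$
|H|^2-2\theta\sum_{i,j}\operatorname{tr}H_{ij}T_{ij}\ge\tfrac1d|a-\theta b|^2-\theta^2|b|^2+\tfrac{\theta^2}4|c|^2 .
$$
Subtracting $\theta$ times (2.4) from (2.3) now gives (2.1).

The first bound in (2.2) follows from (2.5). The second follows by integrating (2.3), since $|\nabla B|^2=|H|^2+\frac14|\omega|^2$. ∎

## 3. Fisher information

For $\rho\in L^2(M;\mathbb H_N)$ with $\rho\ge0$, define
$$
I(\rho)=\sup_B\,\langle\rho,-a-b\rangle,\tag{3.1}
$$
where $B$ runs over the smooth $\mathbb H_N$-valued one-forms. The functional $I$ is nonnegative, convex and lower semicontinuous in $L^2$. It vanishes on constants and is invariant under conjugation by constant unitaries. Let $\mathcal D_N$ be the convex set of those $\rho\ge0$ in $L^2$ for which $I(\rho)<\infty$.

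**Lemma 6.** *(i) Suppose $\rho=vv^*$ with $v\in L^4(M;\mathbb C^{N\times N})$. Then*
$$
I(\rho)=\min\{\|Z\|^2:\ \nabla\rho=Zv^*+vZ^*\}.
$$
*Here $Z$ runs over the $\mathbb C^{N\times N}$-valued $L^2$ one-forms, the equation holds in distributions, and $\min\emptyset=\infty$. In particular, $I(\rho\oplus0)=I(\rho)$.*

*(ii) If $d=3$, the sets $\{\rho\in\mathcal D_N:\bar\rho=1,\ I(\rho)\le K\}$ are compact in $L^2$.*

*Proof.* (i) For an admissible $Z$,
$$
\langle\rho,-a-b\rangle=2\langle Bv,Z\rangle-\|Bv\|^2\le\|Z\|^2 .
$$
Conversely, suppose $I(\rho)<\infty$. Replacing $B$ by its real multiples in (3.1) gives $|\langle\rho,a\rangle|\le2I(\rho)^{1/2}\|Bv\|$. By the Riesz representation theorem, there is $Z$ with $\|Z\|^2\le I(\rho)$ and $-\langle\rho,a\rangle=2\langle Bv,Z\rangle$ for all $B$. This $Z$ is admissible. For the last assertion, use the factor $v\oplus0$.

(ii) Part (i) with $v=\rho^{1/2}$ and Hölder's inequality give
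$$
\|\nabla\rho\|_{L^{4/3}}\le2K^{1/2}\|\rho\|^{1/2}.
$$
In dimension three, $W^{1,4/3}$ embeds compactly in $L^2$, and $\|\rho-\bar\rho\|\le C_M\|\nabla\rho\|_{L^{4/3}}$. So the set is bounded in $L^2$, hence in $W^{1,4/3}$, and is therefore precompact in $L^2$. It is closed by lower semicontinuity. ∎

### Setup for Theorem 2

We may assume $V\ge0$. Let $u_1,\dots,u_N$ be smooth orthonormal sections spanning a space on which the form of $\nabla^*\nabla+\lambda_d-V$ is negative definite. We must show that
$$
N\lambda_d^{d/2}\le\int\operatorname{tr}V^{d/2}.\tag{3.2}
$$

Define $U(x):\mathbb C^N\to\mathcal E_x$ by $U\xi=\sum_j\xi_ju_j$, and put $\rho_0=U^*U$. Then $\rho_0$ is smooth, $\rho_0\ge0$ and $\bar\rho_0=1$.

For a constant $N\times N$ matrix $C$, let $U_C=UC^*$ and $\sigma=C\rho_0C^*=U_C^*U_C$. Since the connection is unitary,
$$
\langle\sigma,-a-b\rangle=2\langle U_CB,\nabla U_C\rangle-\|U_CB\|^2\le\|\nabla U_C\|^2
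$$
for every $B$. The columns of $U_C$ lie in the span of the $u_j$. Therefore
$$
I(\sigma)+\lambda_d\operatorname{tr}\bar\sigma\le\int\operatorname{tr}\big(VU_CU_C^*\big)\qquad\text{for every }C.\tag{3.3}
$$
At each point, $U_CU_C^*$ has the same nonzero eigenvalues as $\sigma$, with multiplicity. The remaining task is to choose $C$.

## 4. Dimension three

Throughout this section, $d=3$.

### 4.1. The symmetric logarithmic derivative

Let $\rho:M\to\mathbb H_N$ be smooth and positive definite. Its *symmetric logarithmic derivative* is the unique Hermitian one-form $B$ with
$$
\nabla_i\rho=\{B_i,\rho\}.\tag{4.1}
$$
Then $\nabla_i\rho^{-1}=-\{B_i,\rho^{-1}\}$. Integration by parts gives
$$
\langle\rho,a\rangle=-2\langle\rho,b\rangle,\qquad\langle\rho^{-1},a\rangle=2\langle\rho^{-1},b\rangle\ge0.\tag{4.2}
$$
By (3.1), and by Lemma 6(i) with $Z=B\rho^{1/2}$,
$$
I(\rho)=\langle\rho,b\rangle=\langle\rho,-a-b\rangle.\tag{4.3}
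$$

**Lemma 7.** *A symmetric logarithmic derivative satisfies*
$$
\langle a+b,a+4b\rangle\ge3\|B\|^2,\tag{4.4}
$$
$$
\|b\|\le2\|a+b\|,\qquad\|\nabla B\|^2\le\|a\|^2+2\|b\|^2.\tag{4.5}
$$

*Proof.* Differentiating (4.1) gives
$$
\nabla_i\nabla_j\rho=\{\nabla_iB_j,\rho\}+\{B_j,\{B_i,\rho\}\}.\tag{4.6}
$$
The left side is symmetric in $i,j$, so $\{\omega_{ij},\rho\}=[c_{ij},\rho]$. At a given point, choose an orthonormal eigenbasis of $\rho$, with eigenvalues $s_k>0$. In this basis,
$$
(\omega_{ij})_{kl}=\frac{s_l-s_k}{s_l+s_k}\,(c_{ij})_{kl}.
$$
Hence $|\omega|\le|c|$. Integrating (2.1), we obtain for every $\theta\ge1$
$$
\|a\|^2+\tfrac52\theta\langle a,b\rangle+\theta^2\|b\|^2\ge3\|B\|^2 .
$$
The case $\theta=2$ is (4.4). The case $\theta=1$, written with $w=a+b$, gives $\|b\|^2\le2\|w\|^2+\langle w,b\rangle$. Hence $\|b\|\le2\|w\|$. The last estimate follows from (2.2) and $|\omega|\le|c|$. ∎

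### 4.2. A regularized equation

The critical points considered below are not known in advance to be smooth or invertible. We approximate them using the following lemma.

**Lemma 8.** *Let $0<\varepsilon\le1$ and $f\in C^\infty(M;\mathbb H_N)$. There is a smooth positive definite $\rho$ whose symmetric logarithmic derivative satisfies*
$$
\rho-\varepsilon\rho^{-1}-(a+b)=f.\tag{4.7}
$$
*The quantity $\|\rho\|+\|a\|+\|b\|$ is bounded in terms of $N$ and $\|f\|$ only.*

*Proof.* **A priori bounds.** Let $\rho$ be a smooth positive definite solution. Pair (4.7) with $\rho$ and with $\varepsilon\rho^{-1}$. By (4.2),
$$
\|\rho\|^2\le\langle f,\rho\rangle+\varepsilon N,\qquad\|\varepsilon\rho^{-1}\|^2\le\langle\rho-f,\varepsilon\rho^{-1}\rangle .
$$
These inequalities bound $\|\rho\|$ and $\|\varepsilon\rho^{-1}\|$, and then (4.7) bounds $\|a+b\|$. By (4.5), the norms $\|a\|$, $\|b\|$ and $\|B\|_{W^{1,2}}$ are bounded as well. All these bounds depend only on $N$ and $\|f\|$. In particular, $B$ is bounded in $L^6$.

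Now fix $\varepsilon$. From (4.1),
$$
\big|\nabla\log\operatorname{tr}(\rho^{\pm1})\big|\le2|B| .
$$
Since $6>3$, Morrey's inequality bounds the oscillation of $\log\operatorname{tr}(\rho^{\pm1})$. Together with the $L^2$ bounds on $\rho^{\pm1}$, this confines the values of $\rho$ to a compact set of positive definite matrices.

Contracting (4.6) and using (4.7), we get the semilinear system
$$
\Delta\rho=\{\rho-\varepsilon\rho^{-1}-f,\rho\}+2\sum_iB_i\rho B_i.\tag{4.8}
$$
Its right side is bounded in $L^3$. Thus $\rho$ is bounded in $W^{2,3}$, and $\nabla\rho$ and $B$ are bounded in $L^r$ for every $r<\infty$. Applying (4.8) again bounds $\rho$ in $C^{1,1/2}$. Schauder estimates then bound $\rho$ in every $C^k$, in terms of $M$, $N$, $\varepsilon$ and norms of $f$. Equation (4.8) also shows that positive definite $C^{2,1/2}$ solutions are smooth.

**Existence.** Replace $f$ by $tf$, with $0\le t\le1$. For $t=0$, the constant $\rho=\sqrt\varepsilon$ is a solution. The set of $t$ for which a solution exists is closed, by the bounds above.

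To see that it is open, put $\mathsf L X=\{X,\rho\}$ and $\mathsf D\eta=\nabla\eta-\{B,\eta\}$ at a solution $\rho$. The variation of $B$ in the direction $\eta$ is $\dot B=\mathsf L^{-1}\mathsf D\eta$. The variation of $-(a+b)$ is
$$
-\operatorname{div}\dot B-\sum_i\{B_i,\dot B_i\}=\mathsf D^*\dot B .
$$
So the linearization of (4.7) is
$$
\eta\longmapsto\eta+\varepsilon\rho^{-1}\eta\rho^{-1}+\mathsf D^*\mathsf L^{-1}\mathsf D\eta .
$$
Since $\mathsf L$ is positive definite, this operator is strongly elliptic, formally self-adjoint and bounded below by $1$. It is therefore an isomorphism from $C^{2,1/2}$ onto $C^{0,1/2}$. The implicit function theorem gives openness, so there is a solution for $t=1$. ∎

### 4.3. Rigidity

Fix $0<\lambda<3/4$, $\delta>0$ and $\Lambda\ge1$. Choose a smooth, bounded, nondecreasing, concave function $h$ on $[0,\infty)$ with $h(s)=s$ for $s\le\Lambda$. Put
$$
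g(s)=h(s_+)^2,\qquad G(s)=\int_0^sg(r)\,dr .
$$
Then $g$ is bounded, nondecreasing, Lipschitz and $C^1$, and $G(s)=s^3/3$ on $[0,\Lambda]$. On $L^2(M;\mathbb H_N)$ define
$$
\Psi(\sigma)=\int\operatorname{tr}G(\sigma)+\frac\delta2|\bar\sigma|^2-\lambda\operatorname{tr}\bar\sigma .
$$
This functional is convex, with gradient
$$
\Psi'(\sigma)=g(\sigma)+\delta\bar\sigma-\lambda .
$$
The gradient is Lipschitz on $L^2$, because a Lipschitz function acts as a Lipschitz map on $\mathbb H_N$ in the Hilbert–Schmidt norm.

**Lemma 9.** *If $\rho$ is smooth and positive definite, with symmetric logarithmic derivative $B$, then*
$$
\langle\Psi'(\rho),a+4b\rangle\ge-4\lambda\|B\|^2 .
$$

*Proof.* Let $g[s,t]$ denote the divided difference, with $g[s,s]=g'(s)$. For $s>t>0$, concavity gives $h(s)/h(t)\le s/t$, that is,
$$
\frac{h(s)-h(t)}{h(s)+h(t)}\le\frac{s-t}{s+t}.
$$
Consequently,
$$
(s+t)\,g[s,t]\le(h(s)+h(t))^2\le2\big(g(s)+g(t)\big).
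$$
This extends to all $s,t>0$ by symmetry and continuity.

In an eigenbasis of $\rho$ at a point, the formula for the derivative of a matrix function gives
$$
(\nabla_ig(\rho))_{kl}=g[s_k,s_l]\,(s_k+s_l)\,(B_i)_{kl}.
$$
Integrating by parts, we obtain
$$
\langle g(\rho),a+4b\rangle=\int\sum_{i,k,l}\Big(2g(s_k)+2g(s_l)-(s_k+s_l)\,g[s_k,s_l]\Big)|(B_i)_{kl}|^2\ge0 .
$$
Finally, $\langle\delta\bar\rho-\lambda,a+4b\rangle=4\langle\delta\bar\rho-\lambda,b\rangle\ge-4\lambda\|B\|^2$. ∎

**Proposition 10.** *Suppose that $\sigma\in\mathcal D_N$ satisfies*
$$
I(\tau)-I(\sigma)\ge\langle\Psi'(\sigma),\tau-\sigma\rangle\qquad\text{for all }\tau\in\mathcal D_N.\tag{4.9}
$$
*Then $\sigma$ is constant.*

*Proof.* Put $f=\sigma+\Psi'(\sigma)$, and choose smooth $f_\varepsilon\to f$ in $L^2$ as $\varepsilon\to0$. Let $\rho_\varepsilon$ solve (4.7) with right side $f_\varepsilon$. Denote the associated fields by $B_\varepsilon,a_\varepsilon,b_\varepsilon$.

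By (4.3), (3.1) and (4.9),
$$
\langle-a_\varepsilon-b_\varepsilon,\rho_\varepsilon-\sigma\rangle\ge I(\rho_\varepsilon)-I(\sigma)\ge\langle f-\sigma,\rho_\varepsilon-\sigma\rangle .
$$
Insert (4.7) and use $\langle\rho_\varepsilon^{-1},\sigma\rangle\ge0$. This yields
$$
\|\rho_\varepsilon-\sigma\|^2\le\langle f_\varepsilon-f,\rho_\varepsilon-\sigma\rangle+\varepsilon N .
$$
Hence $\rho_\varepsilon\to\sigma$ in $L^2$.

Next, (4.7), (4.4) and (4.2) give
$$
\langle\rho_\varepsilon-f_\varepsilon,\,a_\varepsilon+4b_\varepsilon\rangle=\langle a_\varepsilon+b_\varepsilon+\varepsilon\rho_\varepsilon^{-1},\,a_\varepsilon+4b_\varepsilon\rangle\ge3\|B_\varepsilon\|^2 .
$$
Adding Lemma 9, we find
$$
(3-4\lambda)\|B_\varepsilon\|^2\le\langle\rho_\varepsilon+\Psi'(\rho_\varepsilon)-f_\varepsilon,\ a_\varepsilon+4b_\varepsilon\rangle .
$$
The first factor on the right tends to zero in $L^2$. The second is bounded in $L^2$ by Lemma 8. Since $\lambda<3/4$, it follows that $\|B_\varepsilon\|\to0$. Thus $\nabla\rho_\varepsilon=\{B_\varepsilon,\rho_\varepsilon\}\to0$ in $L^1$, and $\nabla\sigma=0$. ∎

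### 4.4. The min–max problem

For $\rho\in\mathcal D_N$ with $\bar\rho>0$, put
$$
m(\rho)=\sup_{C\in GL_N(\mathbb C)}\big[I(C\rho C^*)-\Psi(C\rho C^*)\big].
$$
Let $s_*\in(0,1)$ solve $s_*^2+\delta s_*=\lambda$. It is also the unique solution of $g(s)+\delta s=\lambda$.

**Proposition 11.** *For every such $\rho$ one has $m(\rho)\ge\frac23Ns_*^3$.*

*Proof.* **Step 1: allowing singular matrices.** For constant $Q\ge0$ and $\rho\in\mathcal D_N$, put $\rho_{[Q]}=Q^{1/2}\rho Q^{1/2}$ and
$$
J(Q,\rho)=\inf\big\{\langle Z,QZ\rangle:\ Z\in L^2,\ \nabla\rho=Z\rho^{1/2}+\rho^{1/2}Z^*\big\}.
$$
As a function of $Q$, this is concave, nondecreasing and upper semicontinuous. It satisfies $0\le J(Q,\rho)\le|Q|\,I(\rho)$. Lemma 6(i) with $v=Q^{1/2}\rho^{1/2}$ shows that
$$
J(Q,\rho)\ge I(\rho_{[Q]}),\qquad\text{with equality if }Q>0.\tag{4.10}
$$
Also $J(Q,\rho)=\lim_{\varepsilon\downarrow0}J(Q+\varepsilon,\rho)$. By (4.10), $J(Q,\cdot)$ is therefore convex.

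Set $F(Q,\rho)=J(Q,\rho)-\Psi(\rho_{[Q]})$. Then $F(0,\rho)=0$. If $\bar\rho\ge\kappa>0$, then
$$
F(Q,\rho)\le\big(I(\rho)+\lambda|\bar\rho|\big)|Q|-\tfrac12\delta\kappa^2|Q|^2.\tag{4.11}
$$
By polar decomposition and the properties above,
$$
m(\rho)=\sup_{Q>0}F(Q,\rho)=\max_{Q\ge0}F(Q,\rho)\in[0,\infty).
$$
If $\bar\rho=1$, then
$$
\Psi(\rho_{[Q]})=\int\operatorname{tr}G\big(\rho^{1/2}Q\rho^{1/2}\big)+\frac\delta2|Q|^2-\lambda\operatorname{tr}Q.\tag{4.12}
$$
This is strictly convex in $Q$, so in that case the maximizer is unique.

**Step 2: a minimizer exists.** The functional $m$ is invariant under $\rho\mapsto C\rho C^*$ for invertible $C$. So we may minimize it under the constraint $\bar\rho=1$. It is lower semicontinuous in $L^2$, being a supremum of such functionals. For $\bar\rho=1$, taking $C=1$ gives
$$
I(\rho)\le m(\rho)+N(\sup g+\delta/2).
$$
By Lemma 6(ii), the minimum is attained.

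From now on, $\rho$ is a minimizer with $\bar\rho=1$, $Q$ is the maximizer of $F(\cdot,\rho)$, and $\sigma=\rho_{[Q]}$. Let $\Pi$ be the orthogonal projection onto $\ker Q$.

**Step 3: the variational inequality.** Fix $\eta\in\mathcal D_N$. For $0<t\le1/2$, let $\rho_t=\rho+t(\eta-\rho)$, and let $Q_t$ maximize $F(\cdot,\rho_t)$. Since $\bar\rho_t\ge1/2$, the $Q_t$ are bounded by (4.11). For $R\ge0$ define
$$
\Theta(R)=J(R,\eta)-J(R,\rho)-\langle\Psi'(\rho_{[R]}),\,\eta_{[R]}-\rho_{[R]}\rangle .
$$
Minimality of $\rho$ and convexity of $J(Q_t,\cdot)$ and $\Psi$ give
$$
m(\rho)\le F(Q_t,\rho_t)\le F(Q_t,\rho)+t\,\Theta(Q_t)\le m(\rho)+t\,\Theta(Q_t).
$$
Thus $\Theta(Q_t)\ge0$. Since $\Theta(Q_t)$ is bounded, we also get $F(Q_t,\rho)\to m(\rho)$ as $t\to0$.

Upper semicontinuity and uniqueness of the maximizer imply $Q_t\to Q$. Continuity of $\Psi$ then implies $J(Q_t,\rho)\to J(Q,\rho)$. As $J(\cdot,\eta)$ is upper semicontinuous, we conclude that $\Theta(Q)\ge0$.

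Now let $\tau\in\mathcal D_N$ satisfy $\Pi\tau=0$, and choose
$$
\eta=(Q+\Pi)^{-1/2}\,\tau\,(Q+\Pi)^{-1/2}.
$$
Then $\eta_{[Q]}=\tau$. By (4.10), we have $J(Q,\eta)\le J(Q+\Pi,\eta)=I(\tau)$ and $J(Q,\rho)\ge I(\sigma)$. So $\Theta(Q)\ge0$ gives
$$
I(\tau)-I(\sigma)\ge\langle\Psi'(\sigma),\tau-\sigma\rangle .
$$
This is (4.9) for $\sigma$, regarded as a matrix field on $\operatorname{ran}Q$.

By Proposition 10, $\sigma$ is constant, so $\sigma=\bar\sigma=Q$. This matrix is positive definite on $\operatorname{ran}Q$. Testing with constant $\tau$ near $\sigma$ therefore shows that $\Psi'(\sigma)=0$ on $\operatorname{ran}Q$. Hence
$$
\sigma=Q=s_*(1-\Pi).
$$
This formula holds trivially if $Q=0$.

**Step 4: $Q$ has full rank.** Suppose that $\Pi\ne0$. Almost everywhere, $\rho^{1/2}Q\rho^{1/2}$ has the same eigenvalues as $\sigma$. So $g(\rho^{1/2}Q\rho^{1/2})\le s_*^2$. By (4.12) and $\bar\rho=1$,
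$$
\begin{aligned}
\frac{d}{dt}\Big|_{t=0+}\Psi(\rho_{[Q+t\Pi]})&=\int\operatorname{tr}\big(g(\rho^{1/2}Q\rho^{1/2})\,\rho^{1/2}\Pi\rho^{1/2}\big)-\lambda\operatorname{tr}\Pi\\
&\le(s_*^2-\lambda)\operatorname{tr}\Pi<0 .
\end{aligned}
$$
Since $J(\cdot,\rho)$ is nondecreasing, this contradicts the maximality of $Q$.

Therefore $\sigma$ is $s_*$ times the $N\times N$ identity, and
$$
m(\rho)\ge-\Psi(\sigma)=N\Big(\lambda s_*-\frac{s_*^3}3-\frac{\delta s_*^2}2\Big)\ge\frac23Ns_*^3 .\qquad∎
$$

### 4.5. Proof of Theorem 2 for $d=3$

Choose $\Lambda\ge1$ with $0\le V\le\Lambda^2$. For $0\le y\le\Lambda^2$, the concave function $s\mapsto ys-G(s)$ is maximal at $s=\sqrt y$. Hence $ys\le G(s)+\frac23y^{3/2}$.

Apply this to each pair of eigenvalues of $V$ and $U_CU_C^*$, and sum with the squared overlaps of the eigenvectors as weights. With $\sigma=C\rho_0C^*$, we obtain
$$
\operatorname{tr}(VU_CU_C^*)\le\operatorname{tr}G(\sigma)+\tfrac23\operatorname{tr}V^{3/2}.
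$$
By (3.3) and $\lambda<\lambda_3$, it follows that $I(\sigma)-\Psi(\sigma)\le\frac23\int\operatorname{tr}V^{3/2}$ for every $C$. Proposition 11, applied to $\rho_0$, gives
$$
Ns_*^3\le\int\operatorname{tr}V^{3/2}.
$$
Let $\delta\downarrow0$ and $\lambda\uparrow3/4$. Then $s_*^2\to3/4$, and (3.2) follows. ∎

## 5. Dimension four

Now $d=4$, so $\lambda_d=2$. For $\phi:M\to\mathbb H_N$, write $(\nabla\phi)^2=\sum_i(\nabla_i\phi)^2$.

**Lemma 12.** *Let $\phi$ be smooth, let $0\le t\le1$, and put $Y=\Delta\phi+t(\nabla\phi)^2$. If $Y\le2$ everywhere, then*
$$
\max|\nabla\phi|\le\max|\nabla Y| .
$$

*Proof.* Put $e=|\nabla\phi|^2$. For $t>0$, apply (2.1) with $B=t\nabla\phi$ and $\theta=1$. Then $\omega=0$, $a+b=tY$, and
$$
X=t^2\big(\tfrac12\nabla e-\operatorname{tr}(Y\nabla\phi)\big).
$$
Dividing by $t^2$ gives
$$
\tfrac12\Delta e\ge3e-\tfrac34|Y|^2+\operatorname{tr}(Y\Delta\phi)-|\nabla Y|\sqrt e .
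$$
This inequality does not use the hypothesis $Y\le2$, so it extends to $t=0$ by continuity.

That hypothesis gives
$$
\operatorname{tr}(Y\Delta\phi)=|Y|^2-t\operatorname{tr}\big(Y(\nabla\phi)^2\big)\ge|Y|^2-2e .
$$
Thus $\frac12\Delta e\ge e-|\nabla Y|\sqrt e$. Evaluate this at a maximum point of $e$. ∎

**Proposition 13.** *Let $\rho_0\ge0$ be smooth with $\bar\rho_0=1$. There are a constant matrix $C$ and a smooth $\phi:M\to\mathbb H_N$ such that*
$$
2-\Delta\phi-(\nabla\phi)^2=C\rho_0C^* .
$$

*Proof.* Let $\mathcal T$ be the real vector space of lower triangular complex $N\times N$ matrices with real diagonal. Put
$$
\mathcal X=\mathcal T\times\{\phi\in C^{2,1/2}(M;\mathbb H_N):\bar\phi=0\},\qquad\mathcal Y=C^{0,1/2}(M;\mathbb H_N).
$$
Define the smooth map $\Phi:[0,1]\times\mathcal X\to\mathcal Y$ by
$$
\Phi(t,x)=2-\Delta\phi-t(\nabla\phi)^2-C\rho_0C^*,\qquad x=(C,\phi).
$$
Let $\Gamma$ be the group of diagonal matrices $D$ with entries $\pm1$. It acts on $\mathcal X$ by $D\cdot(C,\phi)=(DC,D\phi D)$, and on $\mathcal Y$ by conjugation. The map $\Phi$ is equivariant.

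Let $\mathcal Z=\Phi^{-1}(0)$. At every point of $\mathcal Z$, the function $\phi$ is smooth by elliptic regularity. We must show that $\mathcal Z$ meets $\{t=1\}$.

**Step 1: $\mathcal Z$ is compact.** Integrating $\Phi=0$ gives
$$
CC^*+t\int(\nabla\phi)^2=2,\tag{5.1}
$$
so $C$ is bounded. Lemma 12 with $Y=2-C\rho_0C^*$ bounds $\nabla\phi$ uniformly. Then $\Delta\phi$ is bounded, and elliptic estimates bound $\phi$ successively in $C^{1,1/2}$, $C^{2,1/2}$ and $C^{3,1/2}$.

**Step 2: $\Gamma$ acts freely on $\mathcal Z$.** Suppose that $D\ne1$ fixes a zero, and put $P=(1-D)/2$. Then $PC=0$, and $\phi$ commutes with $P$. The block $\phi_P$ of $\phi$ on $\operatorname{ran}P$ therefore satisfies
$$
\Delta\phi_P+t(\nabla\phi_P)^2=2 .
$$
By Lemma 12, $\phi_P$ is constant. This contradicts the equation.

**Step 3: the zeros at $t=0$ form one nondegenerate orbit.** At $t=0$, equation (5.1) says that $CC^*=2$. For $C\in\mathcal T$, this means $C\in\sqrt2\,\Gamma$. Each such $C$ determines exactly one $\phi$. Call this orbit $\mathcal Z_0$.

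At $C=\sqrt2$, the derivative in $x$ is
$$
(\dot C,\dot\phi)\longmapsto-\Delta\dot\phi-\sqrt2\,(\dot C\rho_0+\rho_0\dot C^*).
$$
Its mean is $-\sqrt2(\dot C+\dot C^*)$, and $\dot C\mapsto\dot C+\dot C^*$ is a bijection from $\mathcal T$ to $\mathbb H_N$. So the derivative is an isomorphism. At any other point, $\partial_x\Phi$ differs from this one by a compact operator, and hence is Fredholm of index zero.

**Step 4: parity.** Suppose that $\mathcal Z$ does not meet $\{t=1\}$. We first construct equivariant perturbations that vanish at $t=0$.

Let $(t_0,x_0)\in\mathcal Z$ with $t_0>0$, and let $y\in\mathcal Y$. By Step 2, there is a real polynomial $p$ in finitely many continuous linear functionals on $\mathcal X$ such that $p(x_0)=1$ and $p(D\cdot x_0)=0$ for $D\ne1$. The map
$$
(t,x)\longmapsto\frac t{t_0}\sum_{D\in\Gamma}p(D\cdot x)\,DyD
$$
is smooth and equivariant, and its range lies in a finite-dimensional space. It vanishes at $t=0$ and equals $y$ at $(t_0,x_0)$.

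The cokernels of $\partial_x\Phi$ are finite-dimensional, surjectivity is an open condition, and $\mathcal Z$ is compact. So there are finitely many such maps $\psi_1,\dots,\psi_r$ for which
$$
\widetilde\Phi(t,x,\mu)=\Phi(t,x)+\sum_{j=1}^r\mu_j\psi_j(t,x)
$$
has surjective derivative in $(x,\mu)$ at every point of $\mathcal Z\times\{0\}$.

Let $\mathcal S$ be the set of zeros of $\widetilde\Phi$ with $0\le t<1$ at which this derivative is surjective and the stabilizer in $\Gamma$ is trivial. By the implicit function theorem, $\mathcal S$ is a smooth manifold of dimension $r+1$ with boundary $\mathcal Z_0\times\mathbb R^r$. It contains $\mathcal Z\times\{0\}$. Choose an invariant, relatively compact, open neighbourhood $\mathcal O$ of $\mathcal Z\times\{0\}$ in $\mathcal S$.

The coordinate $\mu$ does not vanish on the compact set $\overline{\mathcal O}\setminus\mathcal O$. Thus, for small $\mu_0$, the fibre $\mathcal O\cap\{\mu=\mu_0\}$ is compact and contains $\mathcal Z_0\times\{\mu_0\}$. By Sard's theorem, we may take $\mu_0$ to be a regular value. The fibre is then a compact one-manifold with a free $\Gamma$-action, and its boundary is a single orbit. Its quotient by $\Gamma$ is a compact one-manifold with exactly one boundary point, which is impossible. ∎

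**Proof of Theorem 2 for $d=4$.** Take $C$ and $\phi$ from Proposition 13, and put $B=\nabla\phi$. Then
$$
\sigma:=C\rho_0C^*=2-a-b .
$$
Integrating (2.1) with $\theta=1$ and $\omega=0$ gives $\|a+b\|^2\ge4\|B\|^2$. Therefore
$$
\|\sigma\|^2=4N-4\|B\|^2+\|a+b\|^2\ge4N .
$$
On the other hand, (3.1), (3.3) and the Cauchy–Schwarz inequality give
$$
\|\sigma\|^2=\langle\sigma,2-a-b\rangle\le I(\sigma)+2\operatorname{tr}\bar\sigma\le\|V\|\,\|\sigma\| .
$$
Hence $\int\operatorname{tr}V^2\ge\|\sigma\|^2\ge4N$, which is (3.2). ∎

## 6. The Euclidean inequalities

From now on, integrals are not normalized.

**Proof of Theorem 1.** Fix a finite-dimensional subspace of $C_c^\infty(\mathbb R^d;\mathbb C^n)$ on which the form is negative definite. The form remains negative definite if we replace $V$ by $\min(V_+,k)\mathbf 1_{\{|x|<k\}}$ with $k$ large. It also does so if we replace $A$ by a sufficiently close $L^2_{\rm loc}$ approximation in $C_c^\infty$. We make both replacements.

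Stereographic projection identifies the round metric with $\Omega^2|dx|^2$, where $\Omega=2/(1+|x|^2)$. The connection $\nabla_A=\nabla+iA$ extends smoothly to the trivial bundle over $\mathbb S^d$. Put $u=\Omega^{(d-2)/2}\tilde u$ and $\widetilde V=\Omega^{-2}V$.

For real $f$ one has
$$
|\nabla_A(f\tilde u)|^2=f^2|\nabla_A\tilde u|^2+\nabla f\cdot\nabla(f|\tilde u|^2).
$$
Take $f=\Omega^{(d-2)/2}$, which satisfies $-\Delta f=\lambda_d\Omega^2f$. Integration by parts gives
$$
\int_{\mathbb R^d}\big(|\nabla_Au|^2-u^*Vu\big)\,dx=\int_{\mathbb S^d}\big(|\nabla_A\tilde u|^2+\lambda_d|\tilde u|^2-\tilde u^*\widetilde V\tilde u\big)\,d{\rm vol}.
$$
Also $\int_{\mathbb S^d}\operatorname{tr}\widetilde V^{d/2}\,d{\rm vol}=\int_{\mathbb R^d}\operatorname{tr}V^{d/2}\,dx$. Since $\lambda_d^{d/2}|\mathbb S^d|=S_d^{d/2}$, Theorem 2 gives the inequality.

For optimality, let $S>S_d$. Choose $u\in C_c^\infty(\mathbb R^d)$ with $\|u\|_{L^{2d/(d-2)}}=1$ and $\int|\nabla u|^2<S$. Then $V=S|u|^{4/(d-2)}$ has a bound state, and $\int V^{d/2}=S^{d/2}$. ∎

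The function $u$ in the last paragraph can be chosen radial and supported in the punctured unit ball. We use this below.

**Proof of Corollary 3.** We use the lifting argument of [LW, Hu]. Let $d\ge5$. By approximation on finite-dimensional spaces of test functions, we may assume $0\le V\in C_c^\infty$.

Write points as $(x,y)\in\mathbb R^4\times\mathbb R^{d-4}$, and put $\mathcal V(x)=(-\Delta_y-V(x,\cdot))_-$. Then $-\Delta-V\ge-\Delta_x-\mathcal V$ as forms.

Suppose the latter form is negative definite on a finite-dimensional space of test functions. Take finite-rank orthogonal projections $P_k\to1$ strongly in $L^2(\mathbb R^{d-4})$. For large $k$, the form evaluated at $P_ku$ is still negative definite in $u$. Theorem 1, applied to $P_k\mathcal VP_k$, therefore gives
$$
\mathcal N(-\Delta-V)\le3L^{\rm cl}_{0,4}\int_{\mathbb R^4}\operatorname{tr}\mathcal V(x)^2\,dx .
$$
By the Laptev–Weidl theorem with $\gamma=2$,
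$$
\operatorname{tr}\mathcal V(x)^2\le L^{\rm cl}_{2,d-4}\int_{\mathbb R^{d-4}}V(x,y)^{d/2}\,dy .
$$
Finally, $L^{\rm cl}_{0,4}L^{\rm cl}_{2,d-4}=L^{\rm cl}_{0,d}$. ∎

**Proof of Corollary 4.** Write $x=e^{-t}\vartheta$ with $\vartheta\in\mathbb S^{d-1}$. Put $u=|x|^{-(d-2)/2}v$ and $W=|x|^2V$. For $0\le\alpha\le1$, the form of $-\Delta-(1-\alpha^2)h_d|x|^{-2}-V$ becomes
$$
\iint\big(|\partial_tv|^2+|\nabla_\vartheta v|^2+(\alpha^2h_d-W)|v|^2\big)\,dt\,d\vartheta,\tag{6.1}
$$
and $V_+^{d/2}\,dx=W_+^{d/2}\,dt\,d\vartheta$.

Let $\alpha>0$. Bound $|\nabla_\vartheta v|^2$ from below by $\alpha^2|\nabla_\vartheta v|^2$, and substitute $s=\alpha t$. The result is $\alpha$ times the form (6.1) with parameter $1$ and potential $\alpha^{-2}W$. Theorem 1 bounds the number of negative eigenvalues by
$$
S_d^{-d/2}\alpha^{-d}\iint W_+^{d/2}\,ds\,d\vartheta=\alpha^{1-d}S_d^{-d/2}\int V_+^{d/2}\,dx .
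$$

For the unit ball, take $\alpha=0$ and $t>0$. Define $R\in(0,1)$ by $R^{2-d}=1+(d-2)t$, so that $|dt|=R^{1-d}|dR|$. Since $R^{1-d}\ge R^{d-3}$, the form (6.1) is at least
$$
\int_{|y|<1}\big(|\nabla_yv|^2-R^{2-2d}W|v|^2\big)\,dy,\qquad y=R\vartheta .
$$
Moreover,
$$
\int_{|y|<1}\big(R^{2-2d}W_+\big)^{d/2}dy=\iint W_+^{d/2}\,\big(1+(d-2)t\big)^{d-1}\,dt\,d\vartheta .
$$
Theorem 1 gives the second bound.

Both comparisons of forms are equalities for radial $v$. Radial near-optimizers of the Sobolev inequality therefore show that both constants are optimal. ∎
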